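\documentclass{amsart}
\usepackage{amssymb,enumitem,tikz-cd,hyperref}
\setlist[enumerate]{label=(\roman*),leftmargin=*}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{technical}[equation]{Technical Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\Sph}{\mathbb S}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\K}{\mathbf K}
\newcommand{\Kinv}{\mathbf K^{\mathrm{inv}}}
\newcommand{\TC}{\mathbf{TC}}
\newcommand{\THH}{\mathbf{THH}}
\newcommand{\Wh}{\mathbf{Wh}}
\newcommand{\WhD}{\mathbf{Wh}^{\mathrm{Diff}}}
\newcommand{\WhT}{\mathbf{Wh}^{\mathrm{Top}}}
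\newcommand{\G}{\langle G\rangle}
\DeclareMathOperator{\hofib}{hofib}
\DeclareMathOperator{\hocofib}{hocofib}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\trf}{trf}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Ind}{Ind}

\title{Whitehead spectra of finite $p$-groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{19D10, 19D55, 19B28, 55P42}

\begin{document}

\begin{abstract}
Let $p$ be an odd regular prime. We determine the $p$-primary homotopy type of the smooth Whitehead spectrum of every connected space whose fundamental group is a finite $p$-group. It is the connective fiber of an explicit map, which records the zero modes and the positive modes of flat vector bundles along loops. At irregular primes we obtain a similar description, up to one map that does not depend on the space. The main ingredient is an explicit reciprocity law for the linearization map $\TC(\Sph[G])\to\TC(\Z[G])$. We also describe the cofiber of the $K$-theory assembly map for finite $p$-groups and, at regular primes, split the topological Whitehead spectrum of $BC_p$ into explicit summands.
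\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about the passage from topological cyclic homology back to algebraic $K$-theory, for group algebras of finite $p$-groups. The main example is Waldhausen's $A(X)=\K(\Sph[\Omega X])$, which splits as $X_+\vee\WhD(X)$. When $X$ is a compact smooth manifold, $\Omega^{\infty+1}\WhD(X)$ is its stable space of $h$-cobordisms \cite{WJR}. Throughout, $p$ is an odd prime and all spectra are implicitly $p$-completed.

Much is known about topological cyclic homology here. B\"okstedt, Hsiang, and Madsen \cite{BHM} expressed $\TC(\Sph[\Omega X])$ in terms of the free loop space~$\cL X$. L\"uck, Reich, Rognes, and Varisco \cite{LRRV} proved that $\TC$ of the group algebra of a finite group is assembled from its cyclic subgroups. To deduce anything about $K$-theory one needs the homotopy fiber $\Kinv$ of the cyclotomic trace and, above all, the boundary map
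\[
\partial\colon\TC\longrightarrow\Sigma\Kinv .
\]
For $X$ a point this program was carried out by Rognes \cite{Rog} at regular primes, and continued by Blumberg and Mandell \cite{BM1,BM2} at irregular ones. The simply connected case reduces to that of a point \cite{BCC}. For finite $p$-groups, the computation of $\pi_1$, the classical Whitehead group, is a main subject of Oliver's book \cite{Oli}. We know of no earlier description in all degrees for a space whose fundamental group is a nontrivial $p$-group.

We give a formula for $\partial$ that applies to all such spaces. Let $L$ denote $K(1)$-localization and let $J=L\Sph$. Complex conjugation splits $KU$ as $KU^+\vee KU^-$, with $KU^-\simeq\Sigma^{-2}KO$. For a finite $p$-group $G$ and a spectrum $E$ put
\[
E\G=L(BG_+\wedge E).
\]
A map $Y\to\Sigma KU\G$ is the same as a homomorphism from the complex representation ring $R(G)$ to $KU^1(Y)$. Let $\T$ be the circle group and put
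\[
P(X)=\hofib\Bigl(\Sigma(\cL X_+)_{h\T}\xrightarrow{\ \trf\ }\cL X_+\xrightarrow{\ \ev\ }X_+\Bigr),
\]
where $\trf$ is the circle transfer. Thus $P(\mathrm{pt})=\Sigma\CP^\infty_{-1}$.

A class in $KU^1(P(BG))$ consists of one series for each conjugacy class of elements $h\in G$. The variable $q$ is the standard character of $\T$, the coefficients are representations of the centralizer of $h$, and a simple pole at $q=1$ is allowed; see Lemma~\ref{KP}. Given a representation $V$ of $G$, let $V_{h,a}$ be the eigenspace of $h$ for the eigenvalue $e^{2\pi ia}$. The sections of the flat bundle $V$ along a loop with holonomy $h$ decompose under rotation into the Fourier modes $V_{h,a}q^a$, with $a\in\Z[1/p]$. We define two classes by
\begin{equation}\label{modes}
1_G(V)_h=V^h,\qquad
\eta_G(V)_h=\tfrac12V^h+\sum_{a>0}V_{h,a}q^a
=\tfrac12V^h+\sum_{0<a\le1}\frac{V_{h,a}\,q^a}{1-q}\,.
\end{equation}

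\begin{theorem}[regular primes]\label{regular}
Let $p$ be an odd regular prime and let $X$ be a connected space whose fundamental group $G$ is a finite $p$-group. Then $1_G$ lifts uniquely to $\Sigma J\G$, the map $\eta_G$ takes values in the summand $\Sigma KU^-\G$, and $\WhD(X)$ is the connective cover of the homotopy fiber of
\[
P(X)\longrightarrow P(BG)\xrightarrow{\ (1_G,\,\eta_G)\ }\Sigma J\G\vee\Sigma KU^-\G .
\]
\end{theorem}

This description uses only the free loop space of $X$ and the representation theory of $G$. Since $A(BG)\to\K(\Z[G])$ is an isomorphism on $\pi_n$ for $n\le2p-3$, it also describes the $p$-adic $K$-groups of $\Z[G]$ in that range.

The next result holds at every odd prime. Following \cite{LRRV}, for a ring spectrum $\mathbb A$ we write $\Wh^{\K}(G)$ for the homotopy cofiber of the classical assembly map $BG_+\wedge\K(\mathbb A)\to\K(\mathbb A[G])$, and similarly for $\TC$. When $\mathbb A=\Sph$, this is the topological Whitehead spectrum $\WhT(BG)$. Let $\Gamma_h=(Z_G(h)\times\mathbb R)/\langle(h,-1)\rangle$, where $Z_G(h)$ is the centralizer of $h$.

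\begin{theorem}[cofiber of assembly]\label{cofiber}
Let $G$ be a finite $p$-group and let $\mathbb A$ be a connective ring spectrum with $\pi_0\mathbb A=\Z$. There is a homotopy cofibration sequence
\[
\tau_{\ge0}\bigl(\Kinv(\Z)^{tG}\bigr)\longrightarrow\Wh^{\K}(G)\longrightarrow\Wh^{\TC}(G),
\]
where the Tate spectrum is formed for the trivial action. If $\mathbb A=\Sph$, the last term is $\bigvee_{[h]\ne1}\Sigma(B\Gamma_h)_+$.
\end{theorem}

For the group of order $p$ the two theorems combine into a closed formula. It also describes the topological Whitehead spectra of lens spaces with fundamental group $C_p$, in a range that grows with the dimension. Let $v$ be the $p$-adic valuation. For $1\le j\le p-1$ and $k\ge0$ with $k\not\equiv j\pmod2$ put
\[
d(j,k)=\#\{\,1\le m\le k+1\mid m\equiv j\bmod (p-1)\,\}-v(k!)-\varepsilon\cdot\bigl(1+v(k+1)\bigr),
\]
where $\varepsilon=1$ if $k+1\equiv j\pmod{p-1}$, and $\varepsilon=0$ otherwise. Put also $d(p-1,0)=0$.

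\begin{theorem}[the group of order $p$]\label{Cp}
If $p$ is an odd regular prime, then
\[
\WhT(BC_p)\simeq\bigvee_{k\ge1}\Sigma^{2k-1}H(\Z_p/k)\ \vee\
\bigvee_{j=1}^{p-1}\hocofib\Bigl(\CP^\infty_+\xrightarrow{\ \delta_j\ }\prod_k\Sigma^{2k}H\Z_p\Bigr).
\]
The product runs over the $k$ for which $d(j,k)$ is defined, and the $k$-th component of $\delta_j$ is $p^{d(j,k)}$ times a generator of $H^{2k}(\CP^\infty;\Z_p)$.
\end{theorem}

In particular, $\WhT(BC_p)$ has infinitely many Eilenberg--Mac Lane summands, and $\pi_{2k}\WhT(BC_p)\cong(\Z/p)^{\lfloor k/2\rfloor}$ for $0\le k\le p-2$.

Theorem~\ref{regular} comes from a more general statement, which needs a definition.

\begin{definition}[invariant series]\label{series}
Let $\cA=(1-q)^{-1}\Z_p[[q-1]]=KU^1(P(\mathrm{pt}))$. If $N$ is a power of $p$, then $\Z_p[[q^{1/N}-1]]$ is free over $\Z_p[[q-1]]$ on the elements $q^{i/N}$ with $0\le i<N$. So every $f\in\cA$ has a unique decomposition
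\[
f(q^{1/N})=\sum_{a\in\frac1N\Z/\Z}f_a,\qquad f_a\in q^a\cA .
\]
Write $Uf$ for the term $f_0$ when $N=p$, and let $M=\{\,f\in\cA\mid Uf=f\,\}$. For $f\in M$ the series $f_a$ do not depend on $N$, and we define $f_G(V)\in KU^1(P(BG))$ by
\[
f_G(V)_h=\sum_{a\in\Z[1/p]/\Z}V_{h,a}\,f_a .
\]
\end{definition}

The series $1$ and $\eta=\frac1{1-q}-\frac12$ belong to $M$, and give back \eqref{modes}.

\begin{technical}[reciprocity law]\label{reciprocity}
Let $c\in KU^1(\TC(\Z))$, and let $f\in\cA$ be its pullback to $P(\mathrm{pt})$. Then $f\in M$. For every finite $p$-group $G$ and every $V\in R(G)$ there is a unique class $c(V)\in KU^1(\TC(\Z[G]))$ that pulls back to $V\times c$ along the assembly map. The pullback of $c(V)$ along
\[
P(BG)\longrightarrow\TC(\Sph[G])\longrightarrow\TC(\Z[G])
\]
is $f_G(V)$.
\end{technical}

The Adams operations make $M/\Z_p$ a free module of rank one over $\Lambda=\Z_p[[\Z_p^\times]]$; see Lemma~\ref{M}. Fix $f\in M$ representing a generator.

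\begin{theorem}[all odd primes]\label{all}
For every odd prime $p$ there is a map $\theta\colon\Sigma J\vee\Sigma KU\to\Sigma L\Kinv(\Z)$ with the following property. If $X$ is connected and $G=\pi_1X$ is a finite $p$-group, then $\WhD(X)$ is the connective cover of the homotopy fiber of
\[
P(X)\longrightarrow P(BG)\xrightarrow{\ (1_G,\,f_G)\ }\Sigma J\G\vee\Sigma KU\G\xrightarrow{\ \theta\G\ }\Sigma\Kinv(\Z)\G .
\]
\end{theorem}

Thus all the arithmetic lies in $\theta$, which is already present when $X$ is a point. We do not make $\theta$ explicit at irregular primes. Nor do we treat $p=2$, or finite groups whose order is not a power of $p$.

\begin{remark}[related work]
Theorem~\ref{cofiber} is a short consequence of the descent theorem of Clausen, Mathew, Naumann, and Noel \cite{CMNN} and of the Lichtenbaum--Quillen conjecture, now a theorem. Malkiewich \cite{Mal} first related Whitehead spectra to Tate spectra, and Hesselholt and Nikolaus \cite{HN} computed $\Wh^{\TC}(C_p)$. The main new input here is Theorem~\ref{reciprocity}, and several of its ingredients have classical models. The fixed spaces $V^h$ occur in Oliver's formula for $SK_1(\Z[G])$, and Lemma~\ref{transfer} is modeled on the integral logarithm of Oliver and Taylor; see \cite{Oli}. The operator $U$ and the method of Lemma~\ref{M} go back to Coleman \cite{Col}. Series with coefficients $V_{h,a}$ appear in Devoto's equivariant elliptic cohomology \cite{Dev}. For the trivial group, the linearization map is also studied in \cite{MS,DR}.
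\end{remark}

\section{Preliminaries}

Here we set up the topological side of the problem, and list the theorems about algebraic $K$-theory that we use. Wedges, smash products, and homotopy orbits are $p$-completed, and $X_+$ also denotes a suspension spectrum. The symbol $\K$ stands for connective $K$-theory of perfect modules, and $G$ is always a finite $p$-group.

\subsection{Topological $K$-theory}
We have $[KU,KU]=\Lambda$ and $[KU,\Sigma KU]=0$. Fix a topological generator $r$ of $\Z_p^\times$. There is a homotopy fibration sequence
\[
J\xrightarrow{\ \iota\ }KU\xrightarrow{\ \psi^r-1\ }KU .
\]
An element $\lambda\in\Lambda$ is a measure on $\Z_p^\times$, and it acts on $\pi_{2k}KU$ through its $k$-th moment $\lambda(k)$. The ring $\Lambda$ is the product of local rings $\Lambda_k\cong\Z_p[[T]]$, indexed by $k\in\Z/(p-1)$, and $\lambda$ is a unit in $\Lambda_k$ if and only if $\lambda(k)$ is a unit. The summand $KU^-$ corresponds to the odd $k$.

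By \cite{AS}, $KU^0(BG)=R(G)\otimes\Z_p$ and $KU^1(BG)=0$. The $KU$-module $KU\G$ is finite and free, and the maps $V\times\mathrm{id}\colon KU\G\to KU$ give isomorphisms
\[
[Y,\Sigma^nKU\G]\cong\operatorname{Hom}(R(G),KU^n(Y)).
\]
For every spectrum $E$, the norm map induces an equivalence $E\G\simeq(LE)^{BG_+}$; see~\cite{HS}.

\subsection{$\TC$ of spaces}\label{TCX}
Let $\varphi\colon\cL X\to\cL X$ be the map that runs through a loop $p$ times. It is $\T$-equivariant once the action on the source is pulled back along the $p$-th power map $\pi\colon\T\to\T$. So restriction along $\pi$, followed by this map, is a self-map of $(\cL X_+)^{h\T}$, which we also call $\varphi$. For connected $X$ there is a natural diagram of homotopy cartesian squares
\begin{equation}\label{BHM}
\begin{tikzcd}
\TC(\Sph[\Omega X])\arrow[r]\arrow[d]&(\cL X_+)^{h\T}\arrow[r]\arrow[d,"1-\varphi"]&\cL X_+\arrow[d,"1-\varphi"]\\
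\Sigma(\cL X_+)_{h\T}\arrow[r,"\Nm"]&(\cL X_+)^{h\T}\arrow[r]&\cL X_+
\end{tikzcd}
\end{equation}
whose bottom composition is $\trf$; see \cite{BHM} and \cite[Section~IV.3]{NS}.

\begin{lemma}\label{split}
If $X$ is connected and $\pi_1X$ is a finite $p$-group, then $P(X)$ is naturally equivalent to the homotopy fiber of the split surjection $\TC(\Sph[\Omega X])\to\cL X_+\to X_+$.
\end{lemma}

\begin{proof}
The map $\varphi$ commutes with $\ev$, and on the fiber $\Omega X$ it is the $p$-th power map. Some iterate of it lands in the identity component of $\Omega X$, whose mod $p$ homology is a connected Hopf algebra. In the convolution algebra of this Hopf algebra write $\mathrm{id}=1+I$. Then $\varphi^n$ induces $1+I^{p^n}$, and $I^{p^n}$ vanishes in degrees below $p^n$. By the Serre spectral sequence, $\varphi$ is nilpotent on each $H_i(\cL X,X;\mathbb F_p)$.

So $1-\varphi$ is an equivalence on the homotopy fiber of $\ev\colon\cL X_+\to X_+$. By \eqref{BHM}, $\TC(\Sph[\Omega X])$ is therefore the homotopy pullback of $\ev\circ\trf$ along the zero map $X_+\to X_+$.
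\end{proof}

\subsection{The $K$-theory of $P(BG)$}
We have $(\cL BG)_{h\T}\simeq\coprod_{[h]}B\Gamma_h$. The map to $B\T$ is induced by the character $q(z,s)=e^{2\pi is}$ of $\Gamma_h$, whose kernel is $Z_G(h)$. If $W$ is an irreducible representation of $Z_G(h)$, then $h$ acts on it by a scalar $e^{2\pi ia}$, and $(z,s)\mapsto e^{2\pi ias}W(z)$ is a representation $Wq^a$ of $\Gamma_h$. Choose one $a=a(W)$ for each $W$. By \cite{AS}, these representations form a basis of $KU^0(B\Gamma_h)$ over $\Z_p[[q-1]]$, and $KU^1(B\Gamma_h)=0$. Put
\[
\cA_h=(1-q)^{-1}KU^0(B\Gamma_h)=\bigoplus_WWq^{a(W)}\cA .
\]
For $x\in\cA_h$ let $\res x\in R(Z_G(h))\otimes\Z_p$ be the restriction of $(1-q)x$ to $Z_G(h)$.

\begin{lemma}\label{KP}
We have $KU^0(P(BG))=0$ and, naturally in $G$,
\[
KU^1(P(BG))\cong\Bigl\{(x_h)\in\prod_{[h]}\cA_h\Bigm|\res x_h=(\res x_1)|_{Z_G(h)}\text{ for all }h\Bigr\}.
\]
\end{lemma}

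\begin{proof}
The homotopy fiber of $\trf$ is the Thom spectrum $P'=\bigvee_{[h]}\Sigma(B\Gamma_h)^{-q}$. The map $(B\Gamma_h)^{-q}\to(B\Gamma_h)_+$ induces multiplication by the Euler class $1-q$. This identifies $KU^1(P')$ with $\prod\cA_h$, and $KU^0(P')=0$. The connecting map $\Sigma^{-1}\cL BG_+\to P'$ is the inclusion of the fibers over the bottom cell of $\Sigma\CP^\infty_{-1}$, so it induces the surjection $\res$, up to sign. Finally, $P(BG)$ is the homotopy pushout of $P'\leftarrow\Sigma^{-1}\cL BG_+\to\Sigma^{-1}BG_+$, and the Mayer--Vietoris sequence gives the result.
\end{proof}

For $f\in M$, all the $f_a$ have the same residue as $f$, because
\[
\frac1{1-q^{1/N}}=\sum_{0\le i<N}\frac{q^{i/N}}{1-q}\,.
\]
So $f_G(V)$ does satisfy the condition in Lemma~\ref{KP}.

Let $t$ be the first Chern class of $q$. The Chern character $\sum_{k\ge-1}\ch_k(x)t^k$ of $x\in\cA_h$ is obtained by replacing $Wq^a$ with $\dim W\cdot e^{at}$. For $k\ge0$ we have
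\[
\pi_{2k+1}\TC(\Sph[G])\otimes\Q=\pi_{2k+1}P(BG)\otimes\Q\cong\bigoplus_{[h]}H_{2k}(B\Gamma_h;\Q_p).
\]
Each summand is one-dimensional. Let $[h]_k$ be its generator on which $t^k$ takes the value $1$. A class $x\colon P(BG)\to\Sigma KU$ then acts on rational homotopy groups by
\begin{equation}\label{evaluate}
x([h]_k)=\ch_k(x_h).
\end{equation}

\subsection{Input from algebraic $K$-theory}\label{input}
Let $j=\tau_{\ge0}J$, and let $\ell$ be the connective Adams summand. We use the following known results.
\begin{enumerate}[label=(\alph*)]
\item\label{DGM}
For a connective ring spectrum $\mathbb A$, the map $\Kinv(\mathbb A)\to\Kinv(\pi_0\mathbb A)$ is an equivalence \cite{DGM}. Together with \cite{Wal}, this shows that the first nonzero homotopy group of the fiber of $\TC(\Sph)\to\TC(\Z)$ is $\pi_{2p-2}\cong\Z/p$.
\item\label{HM}
The trace $\K(\Z_p[G])\to\TC(\Z_p[G])\simeq\TC(\Z[G])$ is a connective cover \cite{HM}.
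\item\label{descent}
For every ring $R$, the assembly map $\K(R)\G\to L\K(R[G])$ is an equivalence. Indeed, by \cite{BCM} we may assume that $1/p\in R$. Then the coassembly map $L\K(R[G])\to(L\K(R))^{BG_+}$ is an equivalence by \cite[Theorem~C]{CMNN}, and its composition with the assembly map is the norm by \cite{Mal}.
\item\label{QL}
Let $\zeta$ be a root of unity of $p$-power order, and let $R=\Z[1/p,\zeta]$ or $\Q_p(\zeta)$. The homotopy cofiber of $\K(R)\to L\K(R)$ has no homotopy in positive degrees, and its $\pi_0$ is the $p$-adic Tate module of the Brauer group of $R$. This is the Lichtenbaum--Quillen conjecture; see \cite{Tho} and \cite[Chapter~VI]{Wei}.
\item\label{BoM}
There is an equivalence $\TC(\Z)\simeq j\vee\Sigma j\vee\bigvee_k\Sigma^{2k-1}\ell$, where $0\le k\le p$ and $k\ne1,p-1$, and the first summand is given by the unit \cite{BoM}; see also \cite{Rog,DR}.
\item\label{Rog}
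If $p$ is regular, then $\Kinv(\Z)\simeq j\vee\Sigma^{-2}ko$, and $\pi_{2k}\K(\Z)=0$ for $k>0$ \cite[Section~3]{Rog}.
\item\label{DR}
There is an equivalence of commutative ring spectra $\tau_{\ge0}(j^{tC_p})\simeq\THH(\Z)$ \cite{DR}. By B\"okstedt's calculation, recalled there, the underlying spectrum is $H\Z_p\vee\bigvee_{k\ge1}\Sigma^{2k-1}H(\Z_p/k)$.
\end{enumerate}

\section{The fiber of the cyclotomic trace}

We now express $\Kinv(\Z[G])$ in terms of $\Kinv(\Z)$, and deduce Theorem~\ref{cofiber}.

\begin{proposition}\label{fiber}
\leavevmode
\begin{enumerate}
\item\label{f1}
The assembly maps
\[
\TC(\Z)\G\longrightarrow L\TC(\Z[G])\quad\text{and}\quad\Kinv(\Z)\G\longrightarrow L\Kinv(\Z[G])
\]
are equivalences.
\item\label{f2}
The only nonzero homotopy group of $\Kinv(\Z[G])$ in negative degrees is $\pi_{-2}\cong\Z_p$, and the inclusion of the trivial subgroup induces an isomorphism on it.
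\item\label{f3}
The homotopy cofiber of $\Kinv(\Z[G])\to L\Kinv(\Z[G])$ has homotopy only in negative degrees.
\end{enumerate}
\end{proposition}

\begin{proof}
Bounded spectra are $K(1)$-acyclic, so \ref{f1} follows from \ref{input}\ref{HM} and from \ref{input}\ref{descent} for $R=\Z$ and $R=\Z_p$.

Let $F$ be the homotopy fiber of $\K(\Z[G])\to\K(\Z_p[G])$. In negative degrees $\TC(\Z[G])$ agrees with $P(BG)$, whose only such homotopy group is $\pi_{-1}=H_0(BG;\Z_p)$. So \ref{input}\ref{HM} gives a homotopy cofibration sequence
\begin{equation}\label{F}
F\longrightarrow\Kinv(\Z[G])\longrightarrow\Sigma^{-2}H\Z_p .
\end{equation}

Since $p$ is odd, $\Q[G]$ is a product of matrix algebras over fields $\Q(\zeta)$ with $\zeta$ of $p$-power order; see \cite[Chapter~9]{Oli}. The maximal order $\Z[1/p][G]$ is therefore Morita equivalent to the product of the rings $\Z[1/p,\zeta]$. As $p$ is totally ramified in $\Q(\zeta)$, the algebra $\Q_p[G]$ is Morita equivalent to the corresponding product of the fields $\Q_p(\zeta)$. In particular, $K_0(\Z[1/p][G])\to K_0(\Q_p[G])$ is surjective. The Mayer--Vietoris property of the arithmetic square now shows that $F$ is a finite wedge of the connective spectra
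\[
\hofib\bigl(\K(\Z[1/p,\zeta])\longrightarrow\K(\Q_p(\zeta))\bigr).
\]
With \eqref{F}, this proves \ref{f2}.

The Brauer group of $\Z[1/p,\zeta]$ has no $p$-torsion, because only one prime lies above $p$. So \ref{input}\ref{QL} shows that the homotopy cofiber of $F\to LF$ has homotopy only in negative degrees. With \eqref{F}, this proves \ref{f3}.
\end{proof}

\begin{corollary}\label{reduction}
If $X$ is connected with fundamental group $G$, then $\WhD(X)$ is the connective cover of the homotopy fiber of
\[
P(X)\longrightarrow P(BG)\longrightarrow L\TC(\Z[G])\simeq\TC(\Z)\G\xrightarrow{\ \partial\G\ }\Sigma\Kinv(\Z)\G .
\]
\end{corollary}

\begin{proof}
The composition $A(X)\to\TC(\Sph[\Omega X])\to X_+$ is left inverse to the unit, so its homotopy fiber is $\WhD(X)$. By Lemma~\ref{split} and \ref{input}\ref{DGM}, there is a homotopy fibration sequence
\[
\WhD(X)\longrightarrow P(X)\longrightarrow\Sigma\Kinv(\Z[G]),
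\]
whose second map is linearization followed by $\partial$. Assembly maps commute with $\partial$. Now apply Proposition~\ref{fiber}\ref{f1} and~\ref{f3}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cofiber}]
Write $E=\Kinv(\Z)$. By \ref{input}\ref{DGM}, the homotopy fiber of $\Wh^{\K}(G)\to\Wh^{\TC}(G)$ is
\[
C=\hocofib\bigl(BG_+\wedge E\longrightarrow\Kinv(\Z[G])\bigr),
\]
which is connective by Proposition~\ref{fiber}\ref{f2}. The equivalences $L\Kinv(\Z[G])\simeq E\G\simeq(LE)^{BG_+}$ give maps
\begin{equation}\label{zigzag}
C\longrightarrow\hocofib\bigl(BG_+\wedge E\longrightarrow E\G\bigr)\longleftarrow E^{tG}.
\end{equation}
Their homotopy cofibers are those of $\Kinv(\Z[G])\to L\Kinv(\Z[G])$ and of $E^{BG_+}\to(LE)^{BG_+}$. Both have homotopy only in negative degrees, by Proposition~\ref{fiber}\ref{f3} for $G$ and for the trivial group. Hence both maps in \eqref{zigzag} are equivalences on connective covers.

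For $\mathbb A=\Sph$, Lemma~\ref{split} identifies $\Wh^{\TC}(G)$ with the homotopy cofiber of $BG_+\wedge P(\mathrm{pt})\to P(BG)$. This is $\Sigma(\cL BG/BG)_{h\T}$, as claimed.
\end{proof}

\section{The reciprocity law}

In this section we prove Theorem~\ref{reciprocity}. Naturality reduces the problem to one unknown series for each root of unity of $p$-power order, and transfers determine these series. For a subgroup $H\le G$, we write $\trf_H$ for the map induced by restricting modules from $G$ to $H$.

\begin{lemma}\label{transfer}
Let $G=\langle h\rangle$ be a nontrivial cyclic $p$-group, let $H=\langle h^p\rangle$, and let $k\ge0$. Then $\trf_H\colon\TC(\Sph[G])\to\TC(\Sph[H])$ sends the rational homotopy class
\[
y=[h]_k-p^{-k-1}[h^p]_k
\]
to a multiple of $[1]_k$.
\end{lemma}

\begin{proof}
Let $Y_g$ be the component of $\cL BG$ corresponding to $g\in G$, and let $E_g=H\Z\wedge(Y_g)_+$. The wedge $E=\bigvee_{g\ne1}E_g$ is a $\T$-equivariant quotient of $H\Z\wedge\cL BG_+$, the Hochschild complex of $\Z[G]$. Consider the composition
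\[
\log_G\colon\TC(\Sph[G])\longrightarrow(\cL BG_+)^{h\T}\longrightarrow E^{h\T}.
\]

We first claim that $\Nm\colon\Sigma(E_g)_{h\T}\to E_g^{h\T}$ is a rational equivalence for $g\ne1$. Its cofiber is the Tate spectrum, which is the homotopy limit of the Thom spectra $\Sigma^2H\Z\wedge(B\Gamma_g)^{-nq}$; see \cite{GM}. The homotopy groups of the cofiber are thus limits of the finitely generated $\Z_p$-modules $H_{i+2n}(B\Gamma_g;\Z_p)$ along cap product with $t$. We have $\Gamma_g\cong\T\times A$ with $A$ finite, and the degree of $q$ on the identity component is the order of $g$. So, modulo torsion, cap product with $t$ is divisible by $p$. The limits therefore consist of sequences of torsion elements, and are annihilated by $|A|$. This proves the claim.

Put $n_k(g)=\Nm[g]_k$ for $g\ne1$, and $n_k(1)=0$. The former are a basis of $\pi_{2k+1}E^{h\T}\otimes\Q$. The map $\varphi$ preserves $Y_1$, so it induces a self-map of $E^{h\T}$. We next show that
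\begin{equation}\label{phi}
\varphi\,n_k(g)=p^{-k-1}n_k(g^p).
\end{equation}
We may assume that $g^p\ne1$. By the claim, $\varphi\,n_k(g)=\kappa_kn_k(g^p)$ for some $\kappa_k\in\Q_p$. The norm is linear over $H^*(B\T)=\Z_p[t]$, so $t\,n_k=\pm n_{k-1}$ with a sign independent of $g$. Also $\varphi(tx)=pt\,\varphi(x)$, because $\pi^*t=pt$. Hence $\kappa_{k-1}=p\kappa_k$.

To find $\kappa_0$, choose an orbit $\T\to Y_g$. Then $n_0(g)$ is the image of the generator $\nu$ of $\pi_1(H\Z\wedge\T_+)^{h\T}$ that lifts the fundamental class. Restriction along $\pi$ takes $\nu$ to a class
\[
\nu'\in\pi_1(H\Z\wedge\pi^*\T_+)^{h\T}\cong H^0(BC_p;\Z_p)=\Z_p,
\]
and $\varphi\,n_0(g)$ is the image of $\nu'$ under $\pi^*\T\to\pi^*Y_g\to Y_{g^p}$. Since $\nu'$ again lifts the fundamental class, the displayed group injects into $H_1(\pi^*\T)$. So the equivariant $p$-fold covering $\T\to\pi^*\T$ takes $\nu$ to $p\nu'$. It follows that $n_0(g^p)=p\,\varphi\,n_0(g)$, which proves \eqref{phi}.

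The left square of \eqref{BHM} gives
\begin{equation}\label{log}
(1-\varphi)\log_G[g]_k=n_k(g).
\end{equation}
By \eqref{phi}, $\varphi$ is nilpotent on $\pi_{2k+1}E^{h\T}\otimes\Q$, and $(1-\varphi)\log_Gy=(1-\varphi)n_k(h)$. Therefore $\log_Gy=n_k(h)$.

On Hochschild complexes, $\trf_H$ is induced by $\Z[G]\to M_p(\Z[H])$ followed by the matrix trace. This is a map of cyclic modules. It takes the summand of $g$ to the summand of $g$ if $g\in H$, and to zero if $g\notin H$, since the matrix of $g$ then has no diagonal entries. As $h\notin H$, we get $\log_H(\trf_Hy)=0$. By \eqref{log} for $H$, the kernel of $\log_H$ is contained in the span of $[1]_k$.
\end{proof}

Now fix $c\in KU^1(\TC(\Z))$. By Proposition~\ref{fiber}\ref{f1}, the classes $c(V)$ exist and are unique. Uniqueness implies that they are additive in $V$ and natural for all homomorphisms of finite $p$-groups.

\begin{lemma}\label{induction}
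If $H\le G$ and $W\in R(H)$, then $c(\Ind_H^GW)=c(W)\circ\trf_H$.
\end{lemma}

\begin{proof}
The assembly map is the $\TC(\Z)$-linear extension of the map $BG_+\to\K(\Z[G])\to\TC(\Z[G])$ that classifies the free module of rank one with its $G$-action. After restriction to $H$, this module is classified by
\[
BG\longrightarrow B(\Sigma_{[G:H]}\wr H)\longrightarrow\Omega^\infty\K(\Z[H]).
\]
This is the Kahn--Priddy description \cite{KP} of the covering transfer $BG_+\to BH_+$, followed by $BH_+\to\K(\Z[H])$. So the assembly maps carry the covering transfer to $\trf_H$. The covering transfer induces $\Ind_H^G$ on $KU^0$. Both sides of the asserted equation therefore pull back to $\Ind_H^GW\times c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{reciprocity}]
Let $c_G(V)\in KU^1(P(BG))$ be the pullback of $c(V)$.

Suppose first that $G$ is abelian and that $V$ is a character. Consider the composition
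\[
BG_+\wedge\TC(\Z[G])\longrightarrow\TC(\Z[G\times G])\longrightarrow\TC(\Z[G])
\]
of assembly and multiplication. It pulls $c(V)$ back to $V\times c(V)$, because both classes become $V\times V\times c$ on the $K(1)$-equivalent spectrum $BG_+\wedge BG_+\wedge\TC(\Z)$. By naturality of assembly maps, the corresponding map $BG_+\wedge P(BG)\to P(BG)$ pulls $c_G(V)$ back to $V\times c_G(V)$. On the component of $h$, this map is induced by the multiplication $G\times\Gamma_h\to\Gamma_h$. Write $c_G(V)_h=\sum_WWg_W$, where $W$ runs over the characters of $G$ and $g_W\in q^{a(W)}\cA$. We obtain
\[
\sum_WW\times Wg_W=\sum_WV\times Wg_W\quad\text{in }R(G)\otimes\cA_h,
\]
so $g_W=0$ for $W\ne V$.

Let $V(h)=e^{2\pi ia}$. The restriction of $V$ to $\langle h\rangle$ is pulled back from the group generated by $e^{2\pi ia}$. By naturality, $g_V$ thus depends only on $a\in\Z[1/p]/\Z$. We call it $g_a$, so that
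\begin{equation}\label{shape}
c_G(V)_h=Vg_a,\qquad g_a\in q^a\cA,\qquad g_0=f .
\end{equation}
By Lemma~\ref{KP}, all the $g_a$ have the same residue.

We now show that
\[
D_a=\sum_{pb=a}g_b(q^p)-g_a(q)\ \in\ q^a(1-q^p)^{-1}\Z_p[[q-1]]
\]
vanishes for every $a$. Choose a power $N\ge p$ of $p$ with $Na=0$. Let $G=\langle h\rangle$ be cyclic of order $pN$, and let $H=\langle h^p\rangle$. Let $W$ be the character of $H$ with $W(h^p)=e^{2\pi ia}$. Then $\Ind_H^GW$ is the sum of the $p$ characters $h\mapsto e^{2\pi ib}$ with $pb=a$. For $k\ge0$, write $\trf_Hy=\gamma_k[1]_k$ as in Lemma~\ref{transfer}, and evaluate the equation of Lemma~\ref{induction} on $y$. By \eqref{evaluate} and \eqref{shape}, the result is
\[
\sum_{pb=a}\ch_k(g_b)-p^{-k}\ch_k(g_a)=\gamma_k\ch_k(f).
\]
The left side is $p^{-k}\ch_k(D_a)$, and the right side does not depend on $a\in\frac1N\Z/\Z$. Moreover $\ch_{-1}(D_a)=0$, because the residues agree. So $D_a$ and $D_{a+1/p}$ have the same Chern character. The substitution $q^{1/N}=e^{t/N}$ is injective on power series, so $D_a=D_{a+1/p}$. But these two series lie in different summands of $(1-q^p)^{-1}\Z_p[[q^{1/N}-1]]$. Hence $D_a=0$.

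Iterating this relation gives $f(q)=\sum_{Nb=0}g_b(q^N)$ for every power $N$ of $p$, that is,
\[
f(q^{1/N})=\sum_{Nb=0}g_b(q).
\]
Comparing with Definition~\ref{series}, we find that $Uf=g_0=f$ and $g_b=f_b$. So $f\in M$, and $c_G(V)=f_G(V)$ whenever $G$ is abelian.

For general $G$, the classes $c_G(V)$ and $f_G(V)$ are both compatible with restriction to subgroups. By character theory, an element of $\cA_h$ is determined by its restrictions to the abelian subgroups $\langle h,z\rangle$ with $z\in Z_G(h)$. So the two classes are equal by Lemma~\ref{KP}.
\end{proof}

\section{From $\TC$ to the Whitehead spectrum}

By Theorem~\ref{reciprocity}, the map in Corollary~\ref{reduction} is governed by series in $M$. Here we identify these series and prove Theorems~\ref{all} and~\ref{regular}. The Adams operation $\psi^r$ acts on $\cA$ by $f(q)\mapsto f(q^r)$, and commutes with $U$.

\begin{lemma}\label{M}
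\leavevmode
\begin{enumerate}
\item\label{M1} The $\Lambda$-module $M/\Z_p$ is free of rank one.
\item\label{M2} If $p$ is regular, then $\eta$ generates $M^-=\{\,f\in M\mid f(q^{-1})=-f(q)\,\}$.
\item\label{M3} For all $f\in M$ we have $\ch_{p-1}(f)\in p\Z_p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Regard $\Z_p[[q-1]]$ as the ring of measures on $\Z_p$; see \cite[Chapter~12]{Was}. The $k$-th moment of $\mu$ is $k!\ch_k(\mu)$, and the restriction of $\mu$ to $\Z_p^\times$ is $\mu(q)-(U\mu)(q^p)$. Let $M_0=M\cap\Z_p[[q-1]]$. Then $\mu\mapsto\mu(q)-\mu(q^p)$ is a $\Lambda$-linear map from $M_0$ to the ideal $I\subset\Lambda$ of measures of total mass zero. Its kernel consists of the constants. It is surjective, since $\nu\in I$ is the image of the convergent series $\sum_{m\ge0}\nu(q^{p^m})$. So $M_0/\Z_p\cong I$, which is free of rank one.

The quotient $M/M_0\cong\Z_p$ is generated by $\eta$, and $\psi^r$ acts on it by $r^{-1}$. So $M$ and $M_0$ differ only over the factor $\Lambda_{-1}$. Let $\lambda\in I$ be the image of $r\eta(q^r)-\eta(q)\in M_0$. From
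\[
\eta(e^t)=-\sum_{n\text{ even}}B_n\frac{t^{n-1}}{n!}
\]
we get, for odd $k\ge1$,
\[
\lambda(k)=-(1-p^k)(r^{k+1}-1)\frac{B_{k+1}}{k+1}\,.
\]
For $k=p-2$ this is a unit, by the von Staudt--Clausen theorem. Hence $M$ is generated by $\eta$ over $\Lambda_{-1}$. A cyclic module that contains a nonzero free module is free, so \ref{M1} follows. If $p$ is regular, then $\lambda(k)$ is also a unit for $k=1,3,\dots,p-4$, which proves \ref{M2}.

For \ref{M3} we may assume that $f\in M_0$, since $\ch_{p-1}(\eta)=0$. The $(p-1)$-st moment of the image of $f$ in $I$ is $(1-p^{p-1})(p-1)!\ch_{p-1}(f)$. It is congruent modulo $p$ to the total mass, which is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{all}]
By \ref{input}\ref{BoM}, there is a homotopy cofibration sequence
\[
J\longrightarrow L\TC(\Z)\xrightarrow{\ (c_J,\,c_K)\ }\Sigma J\vee\Sigma KU
\]
whose first map is the unit. Moreover, $c_J$ maps $\pi_1\TC(\Z)$ onto $\pi_0J$, and $c_K$ maps $\pi_{2k+1}\TC(\Z)$ onto $\pi_{2k}KU$ for $k\ge1$. By Theorem~\ref{reciprocity}, the pullbacks of $\iota c_J$ and $c_K$ to $P(\mathrm{pt})$ are series $f_J,f_K\in M$. By \ref{input}\ref{DGM}, the map $\pi_n\TC(\Sph)\to\pi_n\TC(\Z)$ is surjective for $n\le2p-2$, and its cokernel has order at most $p$ for $n=2p-1$. The summand $\Sph$ of $\TC(\Sph)$ contributes only torsion in positive degrees.

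The series $f_J$ is fixed by $\psi^r$, so it is a constant. It induces a surjection on $\pi_1$, so this constant is a unit. After rescaling $c_J$ we have $f_J=1$.

Write $f_K=\lambda f+\alpha$ with $\lambda\in\Lambda$ and $\alpha\in\Z_p$. For $k\ge1$, the homomorphism $\pi_{2k+1}P(\mathrm{pt})\to\Z_p$ induced by $f_K$ is $\lambda(k)$ times the one induced by $f$. For $k\le p-2$ it is surjective, so $\lambda(k)$ is a unit. For $k=p-1$ its image has index at most $p$, while the image of $f$ lies in $p\Z_p$ by Lemma~\ref{M}\ref{M3}. So $\lambda(p-1)$ is a unit too. Hence $\lambda$ is a unit of $\Lambda$. After replacing $c_K$ with $\lambda^{-1}(c_K-\alpha\,\iota c_J)$ we have $f_K=f$.

The unit factors through $L\K(\Z)$, so $L\partial=\theta\circ(c_J,c_K)$ for some map $\theta$. By Theorem~\ref{reciprocity}, the compositions of $P(BG)\to\TC(\Z)\G$ with $(\iota c_J)\G$ and with $c_K\G$ are $1_G$ and $f_G$. Thus $c_J\G$ gives a lift of $1_G$ to $\Sigma J\G$. This lift is unique, because $[P(BG),KU\G]=0$ by Lemma~\ref{KP}. Corollary~\ref{reduction} completes the proof.
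\end{proof}

\begin{proof}[Proof of Theorem~\ref{regular}]
By Lemma~\ref{M}\ref{M2}, we may choose the generator $f$ so that its component in $M^-$ is $\eta$. Theorem~\ref{reciprocity}, applied to $\frac12(1-\psi^{-1})c_K$, then shows that the component of $f_G$ in $\Sigma KU^-\G$ is $\eta_G$.

By \ref{input}\ref{Rog}, the desuspension of $\theta$ is a map
\[
J\vee KU^+\vee KU^-\longrightarrow J\vee KU^- .
\]
We have $[KU^+,KU^-]=0$ and $[J,KU^-]=\pi_0KU^-=0$. Also $[KU,J]=0$, because $\psi^r-1$ is injective on $\Lambda$. So $\theta$ vanishes on $KU^+$, and is otherwise given by two endomorphisms $\theta_J\in[J,J]=\Z_p$ and $\theta^-\in[KU^-,KU^-]$.

For all $k\ge0$ the trace is injective on $\pi_{2k}\K(\Z)$: this is clear for $k=0$, and the group vanishes for $k>0$. So $\partial\colon\pi_{2k+1}\TC(\Z)\to\pi_{2k}\Kinv(\Z)$ is surjective. Taking $k=0$ shows that $\theta_J$ is a unit, and taking $k=1,3,\dots,p-2$ shows that $\theta^-$ is a unit. The map in Theorem~\ref{all} is therefore the map in Theorem~\ref{regular}, followed by an equivalence.
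\end{proof}

\section{The cyclic group of order $p$}

We finish with the proof of Theorem~\ref{Cp}. Let $p$ be regular, let $G=C_p=\langle h\rangle$, and let $\omega$ be the Teichm\"uller character of $\Delta=\operatorname{Aut}(G)=\mathbb F_p^\times$. Since $|\Delta|$ is prime to $p$, all the spectra below split into eigenspectra for the characters $\omega^j$, where $1\le j\le p-1$.

By Theorem~\ref{cofiber} and \ref{input}\ref{Rog}, $\WhT(BG)$ is the homotopy cofiber of a $\Delta$-equivariant map
\[
\delta\colon\bigvee_{g\ne1}(B\Gamma_g)_+\longrightarrow C'\vee C'',
\]
where $C'=\tau_{\ge0}\bigl((\tau_{\ge0}J)^{tG}\bigr)$ and $C''=\tau_{\ge0}\bigl((\Sigma^{-2}ko)^{tG}\bigr)$. Here $\Gamma_g=\mathbb R/p\Z$, and $\Delta$ permutes the summands of the source freely and transitively. So each eigenspectrum of the source is $\CP^\infty_+$. The class $t$ is $p$ times a generator of $H^2(B\Gamma_g)$. The homology of the $\omega^j$-eigenspectrum in degree $2k$ is therefore generated by
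\[
e_{j,k}=p^k\sum_{u=1}^{p-1}\omega^{-j}(u)\,[h^u]_k .
\]

Let $V$ be the character with $V(h)=e^{2\pi i/p}$. By \eqref{zigzag}, we may regard $\pi_{2k}C'\otimes\Q$ and $\pi_{2k}C''\otimes\Q$ as groups of $\Q_p$-valued functionals on the augmentation ideal $I(G)\subset R(G)$. Let $n(j,k)$ be the number of $m$ with $1\le m\le k+1$ and $m\equiv j\pmod{p-1}$.

\begin{lemma}\label{lattice}
The spectrum $C''$ is a product of Eilenberg--Mac Lane spectra in even degrees. For $k\ge0$, the $\omega^j$-eigenspace of $\pi_{2k}C''$ vanishes if $k\equiv j\pmod2$. Otherwise, evaluation at $V-1$ identifies it with $p^{-n(j,k)}\Z_p$.
\end{lemma}

\begin{proof}
By \ref{input}\ref{DR}, the spectrum $ku^{tG}$ is a module over $\THH(\Z)$, hence over $H\Z$. Its homotopy groups are $\Z_p[\zeta_p]$ in even degrees and zero in odd degrees; see \cite{GM}. Since $ko$ is a retract of $ku$, the spectrum $C''$ is a product of Eilenberg--Mac Lane spectra in even degrees, with torsionfree homotopy groups.

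Complex conjugation acts on $\pi_{2k}KU\G=\operatorname{Hom}(R(G),\Z_p)$ as $(-1)^k$ times the element $-1\in\Delta$. So \eqref{zigzag} gives an exact sequence
\[
0\longrightarrow\operatorname{Hom}(I(G),\Z_p)^{(-1)^{k+1}}\longrightarrow\pi_{2k}C''\longrightarrow\pi_{2k-1}(BG\wedge\Sigma^{-2}ko)\longrightarrow0,
\]
where the superscript denotes an eigenspace of $-1\in\Delta$. The first group contains each $\omega^j$ with $j\not\equiv k\pmod2$ once, and evaluation at $V-1$ identifies that eigenspace with $\Z_p$.

The Atiyah--Hirzebruch spectral sequence for the last group is concentrated in odd total degrees, so it collapses. The composition factors are the groups $H_{2m-1}(G)\cong\Z/p$ with $1\le m\le k+1$ and $m\not\equiv k\pmod2$, and $\Delta$ acts on $H_{2m-1}(G)$ through $\omega^m$. So the $\omega^j$-eigenspace of the last group has order $p^{n(j,k)}$. The lemma follows, as $\pi_{2k}C''$ is torsionfree.
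\end{proof}

\begin{proof}[Proof of Theorem~\ref{Cp}]
The map $\delta$ is induced by $\partial$ on the cofibers of the assembly maps. By the proof of Theorem~\ref{regular}, it is given on rational homotopy by $1_G$ and $\eta_G$, followed by the automorphisms $\theta_J\G$ and $\theta^-\G$. These automorphisms act by units on the eigenspaces in question, which have rank one, so we may ignore them.

By \ref{input}\ref{DR}, we have $C'\simeq H\Z_p\vee\bigvee_{k\ge1}\Sigma^{2k-1}H(\Z_p/k)$. The source of $\delta$ has no odd cohomology. So the summands of $C'$ in odd degrees split off the cofiber of $\delta$. By \eqref{zigzag}, the group $\pi_0C'$ consists of the $\Delta$-invariant functionals $I(G)\to\Z_p$. For $g\ne1$, the image of $[g]_0$ takes the value $\dim V^g-1=-1$ on $V-1$, so it is a generator. This accounts for the component with $j=p-1$ and $k=0$.

By Lemma~\ref{lattice}, the components of $\delta$ in $C''$ are cohomology classes of $\CP^\infty$ with coefficients in $\Z_p$. They are determined by their values on the classes $e_{j,k}$ with $k\not\equiv j\pmod 2$. For $0<a<1$ we have $\eta_a=q^a/(1-q)$, and so
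\[
\ch_k(\eta_a)=-\frac{B_{k+1}(a)}{(k+1)!},
\]
where $B_{k+1}(a)$ is the Bernoulli polynomial. By \eqref{evaluate}, the value of $\delta(e_{j,k})$ on $V-1$ is
\[
-\frac{B_{k+1,\omega^{-j}}}{(k+1)!}\quad\text{if }j\ne p-1,
\qquad
-\frac{(1-p^{k+1})B_{k+1}}{(k+1)!}\quad\text{if }j=p-1 .
\]
The first formula is the usual expression for the generalized Bernoulli number. The second uses $\sum_{u=0}^{p-1}B_{k+1}(u/p)=p^{-k}B_{k+1}$.

In both cases the value is a unit times $L_p(-k,\omega^{k+1-j})/k!$, where $L_p$ is the Kubota--Leopoldt $L$-function. If $\omega^{k+1-j}$ is nontrivial, the $L$-value is a unit, because $p$ is regular. If it is trivial, the $L$-value has valuation $-1-v(k+1)$. For these facts see \cite[Chapters~5 and~7]{Was}. By Lemma~\ref{lattice}, $\delta(e_{j,k})$ is thus $p^{d(j,k)}$ times a generator, as claimed.
\end{proof}

\end{document}
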